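# Log smooth reduction of unitary and Hilbert modular Shimura varieties at depth zero

Claude

*Autonomous unpublished manuscript*

## 1. — Statement of the main result

Let $p$ be a prime, $k=\overline{\mathbb F}_p$, $W=W(k)$, and let $F_0$ be a totally real field. We consider Shimura varieties $\mathrm{Sh}_K$ of two kinds, with $K=K^pK_p$ and $K^p$ small.

In the *unitary case*, $\mathrm{Sh}_K$ is attached to PEL data as in [RZ, ch. 6], for a simple algebra $B$ whose centre $F$ is a CM extension of $F_0$. We assume that the primes of $F_0$ above $p$ are unramified in $F$. The group $K_p$ is any parahoric subgroup, that is, the stabilizer of a self-dual multichain of lattices $\mathcal L$. In the *Hilbert case*, $\mathrm{Sh}_K$ is a Hilbert–Blumenthal variety for $F_0$, and $K_p$ is the stabilizer of an $\mathcal O_{F_0}\otimes\mathbb Z_p$-lattice.

The signatures, the local invariants of $B$ and the ramification of $p$ in $F_0$ are arbitrary, and $p=2$ is allowed.

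Let $L$ be the extension of $W[1/p]$ generated by the conjugates of $F_0$, with ring of integers $\mathcal O$ and uniformizer $\varpi$. Let $S$ be the closure of $\mathrm{Sh}_{K,L}$ in the moduli scheme over $\mathcal O$ defined in [RZ] or [DP]. Let $K_p^+$ be the pro-$p$ radical of $K_p$, and put $K^+=K^pK_p^+$. In the Hilbert case this is the full level structure at the product of the primes above $p$.

The problem is to find a model of $\mathrm{Sh}_{K^+}$ with controlled singularities. Pappas and Rapoport [PR 2] single out the levels containing $K_p^+$ as the range in which a systematic theory may be hoped for. The closest earlier results are the following.

- Katz and Mazur [KM] construct regular models of modular curves.
- In the Lubin–Tate case (signature $(1,n-1)$ at a single place), Yoshida [Y] obtains a regular model with normal crossings for the first congruence subgroup. For the pro-$p$ Iwahori subgroup in this signature, see [HR].
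- Pappas [P] studies Hilbert modular varieties of level $\Gamma_1(p)$. Pappas and Rapoport [PR 2] construct models of pro-$p$ Iwahori level in many PEL cases, which they expect to be rarely normal.
- Takaya [T] constructs depth-zero models in great generality, using shtukas and equivariant compactifications. He recovers Yoshida's model in the Lubin–Tate case. Regularity is not established in general.
- For resolutions at the parahoric level itself, see [F], [G] and [YZZ].

**Theorem A.** — *There is a regular scheme $S^+$, proper over $S$ and with generic fibre $\mathrm{Sh}_{K^+,L}$, which is log smooth over $\mathcal O$ and whose special fibre is supported on a normal crossings divisor. The action of $K/K^+$ and the prime-to-$p$ Hecke correspondences extend to $S^+$.*

*Remark*: It follows that $\mathrm{Sh}_{K^+}$ has potentially semistable reduction (5.1).

Let $\mathcal G$ be the parahoric group scheme and $M$ the local model. The reductive quotient $G$ of $\mathcal G_{\mathbb F_p}$, with Frobenius $\sigma$, becomes over $k$ a product of groups $\mathrm{GL}(Q_\alpha)$. To each $\alpha$ is attached a sheaf $N_\alpha$ on $M$, the cokernel of a map between universal Lie algebras. Let $\mathcal C$ be the space of complete collineations over $\prod\mathrm{End}(Q_\alpha)$. These objects are defined in 2.1 and 2.2. We deduce Theorem A from two statements of linear algebra.

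**Theorem B.** — *a) There is a proper $\mathcal G$-equivariant morphism $\widetilde M\to M$, which is an isomorphism over $L$, such that $\widetilde M$ is regular and log smooth over $\mathcal O$, its reduced special fibre has strict normal crossings, and all Fitting ideals of the $N_\alpha$ are invertible on $\widetilde M$.*

*b) The Lang map $h\mapsto b=\sigma(h)h^{-1}$ extends to a projective morphism $\widetilde G\to\mathcal C_k$, where $\widetilde G$ is log smooth over $k$ with interior $G_k$. The left translations by $G_k$ and the right translations by $G(\mathbb F_p)$ extend to $\widetilde G$.*

In section 2, we assume Theorem B, construct $S^+$, and state a reduction principle describing its local rings in terms of a scheme of characteristic $p$.

In section 3, we prove this principle. This is the main step.

In section 4, we prove Theorem B by gluing copies of Lafforgue's compactification of $\mathrm{PGL}_n^3/\mathrm{PGL}_n$.

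Section 5 contains consequences and remarks.

## 2. — A reduction to characteristic $p$

### 2.1. — Lattice chains

Only the $p$-adic part of the data will be used. In the Hilbert case we replace the universal abelian scheme by its product with its dual. This gives $p$-adic unitary data with $F=F_0\times F_0$, and the associated level cover is a disjoint union of copies of the one we want. So we treat both cases as unitary.

By our assumption, the involution permutes freely the local factors $\mathcal O_\tau$ of $\mathcal O_F\otimes W$. Choose one $\tau$ in each orbit. Write $\mathcal O_\tau=W[\pi]/(P)$, where $\pi$ is an indeterminate and $P$ is an Eisenstein polynomial. By duality and Morita equivalence, a polarized chain of type $\mathcal L$ over a $W$-algebra consists of an invertible module (the target of the pairing) and, for each chosen $\tau$, a diagram locally isomorphic to $\mathbf\Lambda/P\mathbf\Lambda$.

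Here $\mathbf\Lambda$ is the standard cyclic diagram
$$\mathbf\Lambda_i=(Q_i\oplus Q_{i-1}\oplus\dots\oplus Q_{i-N+1})\otimes W[\pi],\qquad i\in\mathbb Z/N.$$
The $Q_i$ are free $W$-modules, the map $\mathbf\Lambda_{i-1}\to\mathbf\Lambda_i$ has cokernel $Q_i$, and the cyclic composites equal $\pi$. For every cyclic diagram $\mathbf N$ with cyclic composites $\pi$, we have
$$\mathrm{Hom}(\mathbf\Lambda,\mathbf N)=\bigoplus_i\mathrm{Hom}_W(Q_i,\mathbf N_i).\tag{2.1.1}$$
Hence a trivialization of a chain of finite projective modules lifts along any ideal contained in the Jacobson radical.

The group $\mathcal G$ is smooth with connected fibres, and its torsors are Zariski locally trivial. We have $G_k=\prod_\alpha\mathrm{GL}(Q_\alpha)_k$. The index $\alpha$ runs over the pairs $(\tau,i)$ and one further index $0$, with $Q_0=W$ corresponding to the similitude factor. The group $H=\prod\mathrm{GL}(Q_\alpha)$ is a subgroup of $\mathcal G_W$. The cover $\mathrm{Sh}_{K^+}\to\mathrm{Sh}_K$ is a $G(\mathbb F_p)$-torsor, whose sections we call *level structures*.

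The local model $M$ is the closure of the flag variety in the $\mathcal O$-scheme of locally free quotient diagrams $(\mathfrak t_{\tau,i})$. Let $d$ be its relative dimension. Put
$$N_{(\tau,i)}=\mathrm{coker}(\mathfrak t_{\tau,i-1}\to\mathfrak t_{\tau,i}),\qquad N_0=\mathcal O_M/p.$$
Each $N_\alpha$ is a quotient of $Q_\alpha\otimes\mathcal O_M/p$.

The scheme $S$ is flat of relative dimension $d$ and carries a polarized chain $X$ of $p$-divisible groups. Its de Rham homology defines a morphism $S\to[M/\mathcal G]$ [RZ, ch. 3 and 6]. By Serre–Tate theory, the completed local ring of $S$ at a closed point $s$ of the special fibre is a quotient of the deformation ring of $X_s$.

### 2.2. — Toroidal conventions

The *interior* of a log scheme is the locus where its log structure is trivial. Log fibre products are fine and saturated. By a *subdivision* we mean a log blow-up. Actions of smooth groups with connected fibres lift to subdivisions. A log regular scheme has a functorial subdivision which is regular with strict normal crossings boundary [IT].

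We use the following form of Kato's criterion [K]. Suppose that a regular $\mathcal O$-scheme has parameters $(y,z)$ at a closed point, with $\varpi=e\,y^m$, where $e$ is a unit and all $m_i>0$. Then it is log smooth there exactly when $d\log\varpi\neq0$. This means that some $m_i$ is prime to $p$, or that $e|_{y=0}$ has nonzero differential at the point.

Let $\mathrm{Mat}=\prod\mathrm{End}(Q_\alpha)$, and let $\mathcal C\to\mathrm{Mat}$ be the blow-up of the ideals of minors of all sizes. It is smooth, and its boundary is a strict normal crossings divisor $\Delta_1\cup\dots\cup\Delta_\ell$. It is covered by the two-sided translates of a chart $U^-\times\mathbb A^\ell\times U$, where $U^-$ and $U$ are the lower and upper unipotent groups. On this chart each matrix has the form
$$u^-\,\mathrm{diag}(c_1,\ c_1c_2,\ c_1c_2c_3,\dots)\,u^+,\tag{2.2.1}$$
and the $c$'s are equations of the $\Delta_l$.

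### 2.3. — The parahoric level

Let $S'$ be the closure of the generic fibre in $S\times_{[M/\mathcal G]}[\widetilde M/\mathcal G]$. It is a scheme, proper over $S$.

**Lemma 2.3.1.** — *Let $s$ be a closed point of $S'_k$, and let $R=\widehat{\mathcal O}_{S',s}$. Then $R$ pro-represents the deformations of $X_s$ equipped with a lift of the Hodge filtration to $\widetilde M$. Any trivialization of the de Rham chain over $R$ which is the crystalline one along all tangent vectors of $S'_k$ identifies $R$ with a completed local ring of $\widetilde M$.*

*Proof*: By rigidity of homomorphisms of $p$-divisible groups, the functor is pro-represented by a ring $R^\natural$, and $R^\natural$ surjects onto $R$. Choose a trivialization of the stated kind over $R^\natural$. By Grothendieck–Messing theory, the resulting map $\mathrm{Spec}\,R^\natural\to\widetilde M$ is injective on tangent vectors. We obtain surjections $\widehat{\mathcal O}_{\widetilde M}\to R^\natural\to R$. The first ring is a domain of dimension $d+1=\dim R$, so both maps are bijective. $\square$

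The components of $\widetilde M_k$ are $\mathcal G$-stable, so they define regular divisors $D_1,\dots,D_r$ on $S'$. On $\widetilde M$, each $N_\alpha$ is locally presented by a diagonal matrix as in (2.2.1). We write $\sum_i a_{li}D_i$ for the divisor of the entry $c$ corresponding to $\Delta_l$.

### 2.4. — Dieudonné theory

We use the covariant form of prismatic Dieudonné theory ([ALB, §4 and §5.2]; see also [Lau], [IKY]). To a $p$-divisible group $X$ over $T$ and a bounded prism $(\mathfrak A,I)$ over $T$, it attaches a finite projective $\mathfrak A$-module $\mathcal M$ with a map $\Psi:\mathcal M\to\varphi^*\mathcal M$. This is compatible with base change, with maps of prisms and with Cartier duality. It has the following properties.

**(D1)** The module $\varphi^*\mathcal M/I$ is the de Rham homology of $X$ over $\mathfrak A/I$, and $\mathrm{coker}\,\Psi$ is its quotient $\mathrm{Lie}\,X$. If $I=(p)$, then $\varphi^*\mathcal M$ is the value of the crystalline Dieudonné crystal.

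**(D2)** Let $\mathfrak A$ be a power series ring over $W$, with $\varphi$ raising the variables to the $p$-th power. Let $I=(E)$, where $E$ has constant term $p$. Then $X\mapsto(\mathcal M,\Psi)$ is an equivalence between $p$-divisible groups over $\mathfrak A/I$ and pairs such that $E$ kills $\mathrm{coker}\,\Psi$.

**(D3)** Let $T$ be perfectoid and $p$-torsion free, and let $\mathfrak A=W(T^\flat)$. Under tilting, the Tate module of $X$ over $T[1/p]$ corresponds to the local system of solutions of $\Psi m=\varphi^*m$ over $T^\flat[1/p^\flat]$.

Now let $X$ be a polarized chain whose de Rham chain is trivial. By (2.1.1) and (D1), the chain $\mathcal M$ can be trivialized on the prisms of (D2) and (D3). Then $\Psi$ is an element of $\mathcal G(\mathfrak A[1/I])$. Let $b$ be its image in $G$ after reduction modulo $p$. We have
$$b\in\mathrm{Mat}(\mathfrak A/p),\qquad \mathrm{coker}\,b_\alpha=N_\alpha .$$
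In the situation of (D3), level structures over $T[1/p]$ correspond to elements $h\in G(T^\flat[1/p^\flat])$ with $bh=\sigma(h)$. A change of trivialization replaces $(b,h)$ by $(\sigma(g)bg^{-1},gh)$, with $g\in G(T^\flat)$.

### 2.5. — Construction of $S^+$

Let $x_1,\dots,x_r$ be the coordinates on $\mathbb A^r_k$. Choose a $G(\mathbb F_p)$-equivariant subdivision $Z$ of $\mathbb A^r\times\widetilde G$ which is regular with strict normal crossings boundary, and on which each ideal $(x^{a_l})+\mathcal O(-\Delta_l)$ is invertible. The group $\mathbb G_m^r\times G$ acts on $Z$.

Let $Z_0$ be the normalization of $\mathbb A^r\times\mathrm{Mat}$ in $Z$. The interior $\mathbb G_m^r\times G$ of $Z$ has trivial Picard group, so $Z$ has an ample divisor supported on the boundary. Sum its $G(\mathbb F_p)$-translates, subtract a large multiple of the divisor of $\prod x_i\prod\det b_\alpha$, and pass to a multiple. This exhibits $Z$ as the blow-up of an ideal $\mathcal J\subset\mathcal O(Z_0)$. The ideal $\mathcal J$ is invariant under $\mathbb G_m^r\times G\times G(\mathbb F_p)$, and it contains a power of $\prod x_i\prod\det b_\alpha$.

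Let $S_1$ be the normalization of $S'$ in $\mathrm{Sh}_{K^+,L}$. A *valued point* of an $\mathcal O$-scheme will mean a point with values in $\mathcal O_C$, where $C$ is a complete algebraically closed extension of $L$ with real valuation $v$.

Let $\xi$ be a valued point of $S_1$. It gives an element $h\in G(C^\flat)$. Choose $x_i^\flat\in\mathcal O_{C^\flat}$ with the same valuation as a local equation of $D_i$ at $\xi$. Then $(x^\flat,h)\in Z_0(\mathcal O_{C^\flat})$, and we put
$$\psi(\xi)=v\big(\mathcal J(x^\flat,h)\big).$$
By the invariance of $\mathcal J$, this does not depend on the choices and is $G(\mathbb F_p)$-invariant. The ratio $\psi/v(p)$ is bounded.

**Lemma 2.5.1.** — *Let $D$ be a normal domain, flat over $\mathcal O$, with absolute integral closure $\overline D$. Let $T$ be the $p$-adic completion of $\overline D$, a perfectoid ring. Let $I\subset T^\flat$ be a finitely generated ideal containing a power of $p^\flat$. Then there are an ideal $J\subset D$ containing a power of $p$, and an integer $N>0$, with the following property. For each valued point $\xi$ of $D$, the number $v(\xi J)/N$ is an average of numbers $v(\bar\xi^\flat I)$, where $\bar\xi$ runs over finitely many extensions of $\xi$ to $T$.*

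*Proof*: Choose $m$ with $p^\flat\in I^{1/p^m}$. Since $T^\flat/p^\flat=\overline D/p$, we can lift generators of $I^{1/p^m}$ to elements $g_1,\dots,g_a\in\overline D$. Put $g_0=p$. Take the norm of the linear form $\sum g_iX_i$ from a finite Galois extension containing the $g_i$. By Gauss's lemma, the $p^m$-th power of the ideal of its coefficients has the required property. $\square$

Apply this to a small connected affine open $\mathrm{Spec}\,D$ of $S_1$. The level structure and compatible $p$-power roots of the equations of the $D_i$ define a $T^\flat$-point of $Z_0$. Taking $I=\mathcal JT^\flat$, we obtain an ideal $J$ such that
$$v(\xi J)=N\psi(\xi)\quad\text{for all }\xi.\tag{2.5.2}$$
By the valuative criterion for integral closure, the normalized blow-up of $J$ depends only on $\psi$. These blow-ups therefore glue to a normal scheme $S^+$, proper over $S$, with an action of $G(\mathbb F_p)$. The choices of $\widetilde M$, $Z$ and $\mathcal J$ involve only the $p$-adic data. So the construction commutes with étale base change on $S$, and the prime-to-$p$ Hecke correspondences extend.

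### 2.6. — The model in characteristic $p$

Fix a closed point $s\in S'_k$, lying exactly on $D_1,\dots,D_{r_0}$, and let $R=\widehat{\mathcal O}_{S',s}$. Choose regular parameters $(x,t)$ of $R$, where $x_1,\dots,x_{r_0}$ are equations of these divisors. There are $n=d+1$ parameters in all. Put $x_i=1$ for $i>r_0$. Write $\varpi=e\,x^m$ with $e$ a unit. If some $m_i$ is prime to $p$, we arrange that $e=1$.

Write $R=\mathfrak S/(E)$, where $\mathfrak S=W[[x,t]]$, $E=p-\tilde u$, and $\tilde u$ is a unit times a power of $x^m$. Put $A=k[[x,t]]$, and let $u\in A$ be the image of $\tilde u$, so that $A/u=R/p$. We also write $e$ for a lift of $e$ to $\mathfrak S$ and for its image in $A$.

Trivialize $\mathcal M(X)(\mathfrak S)$. By (D1) this trivializes the de Rham chain, and so gives a map $q:\mathrm{Spec}\,R\to\widetilde M$. A tangent vector of $S'_k$ lifts to a map of prisms $\mathfrak S\to W[\epsilon]/(\epsilon^2)$, where $\varphi(\epsilon)=0$. There the matrix $\varphi(\Psi)$ is constant. The crystalline trivialization is the unique Frobenius-equivariant one lifting the identity, so it agrees with ours. By Lemma 2.3.1, *the map $q$ is an isomorphism on completions*.

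Let $\mathcal P$ be the scheme over $\mathbb A^r\times\mathcal C_k$ classifying generators $\varepsilon_l$ of the sheaves $\mathcal O(\Delta_l)$ such that $x^{a_l}\varepsilon_l$ is the canonical section. It is smooth over $\mathbb A^r$. Let $Z^\circ\subset Z$ be the open subset on which $\mathrm{div}(x^{a_l})$ equals the pull-back of $\Delta_l$ for all $l$. The morphism $Z^\circ\to\mathcal P$ is proper, because on $Z$ each $\varepsilon_l$ extends to a section of the associated $\mathbb P^1$-bundle.

The module $\mathrm{coker}\,b_\alpha=N_\alpha$ is a direct sum of quotients of $A/u=R/p$ by monomials dividing $u$ and dividing one another. Hence $(x,b)$ defines a map $\mathrm{Spec}\,A\to\mathcal P$. We form the fibre product of schemes
$$Y=\mathrm{Spec}\,A\times_{\mathcal P}Z^\circ .$$
It is proper over $A$ and closed in $\mathrm{Spec}\,A\times Z$. Let $A^+$ be the normalization of $A$ in the étale cover $bh=\sigma(h)$ of $A[1/u]$.

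**Proposition 2.6.1.** — *The scheme $Y$ is regular. At each of its closed points, the equations of the boundary components of $Z$ through that point form part of a regular system of parameters, and $d\log(e\,x^m)\ne0$. Moreover $Y$ is the normalized blow-up of $\mathcal JA^+$.*

*Proof*: Put $\mathbf G=\mathbb G_m^{r-r_0}\times G$, where the torus scales the $x_i$ with $i>r_0$ and $G$ acts by $\sigma$-conjugation. We first show that $\mathbf G\times\mathrm{Spec}\,A\to\mathcal P$ is surjective on tangent spaces at $(1,s)$.

The $x$-directions and the torus account for the tangent space of $\mathbb A^r$. Since $d\sigma=0$, the Lie algebra of $G$ acts by right multiplication. In the chart (2.2.1), right multiplication gives all directions of $U$ and of the $\varepsilon_l$. It also gives the direction of a matrix entry of $U^-$ whenever the ratio of the two corresponding diagonal entries is a unit.

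The remaining directions in the fibre of $\mathcal P$ are those of a product $\mathrm{Fl}$ of partial flag varieties. If $b_\alpha=g_1\,\mathrm{diag}(d_1,d_2,\dots)\,g_2$, the steps of the flag are
$$\mathrm{Fil}_j=\text{the span of the columns of }g_1\text{ of index }i\text{ with }d_i\mid d_j .$$
So we must show that these flags define a submersion from the stratum $\mathrm{Spec}\,k[[t]]$ to $\mathrm{Fl}$.

On the stratum, $\mathrm{Fil}_j$ is the image of the set of elements of $Q_\alpha\otimes A/u$ whose class in $N_\alpha$ is killed by $d_j$. This description uses only the quotient map $Q_\alpha\otimes R/p\to N_\alpha$. The same formula therefore defines a morphism from the corresponding stratum of $\widetilde M_k$ to $\mathrm{Fl}$, and our map is its composite with $q$. That morphism is $H_k$-equivariant, hence a submersion. This proves the surjectivity.

We have $\mathbf G\times Y\simeq(\mathbf G\times\mathrm{Spec}\,A)\times_{\mathcal P}Z^\circ$. Hence, for a closed point $\eta\in Y$, the completed local ring of $\mathbf G\times Y$ at $(1,\eta)$ is a power series ring over a completed local ring of $Z$. This gives the regularity and the assertion on the boundary. It also shows that $Y[1/u]=\mathrm{Spec}\,A^+[1/u]$ is dense in $Y$. The last assertion follows, because $\mathcal J\mathcal O_Y$ is ample.

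It remains to consider $d\log(e\,x^m)$. If some $m_i$ is prime to $p$, then $e=1$. The form $d\log x^m$ vanishes nowhere on $Z$, since $Z\to\mathbb A^r$ is log smooth, so it does not vanish at $\eta$.

Suppose that $p$ divides every $m_i$. Then $e$ has nonzero differential on the stratum, since $\widetilde M$ is log smooth. The derivations of $R$ coming from $\mathrm{Lie}\,H$ kill $\varpi$ and preserve each ideal $(x_i)$, so they kill $e$ modulo $p$. Thus the flags and $e$ together define a submersion to $\mathrm{Fl}\times\mathbb G_m$. We can therefore take $e-e(s)$ as one of the power series variables above, and $d\log(e\,x^m)=d\log e\neq0$. $\square$

### 2.7. — Lifting the local rings of $Y$

Let $\eta$ be a closed point of $Y$. Choose parameters $(y,z)$ in $\mathcal O_{Y,\eta}$, where the $y_j$ are the boundary equations, and put $A'=\widehat{\mathcal O}_{Y,\eta}=k[[y,z]]$. We arrange that $z=(z',z'')$, where the $z'_j$ are some of the $t_j$, and all the $t_j$ lie in $(y,z')+(z'')^2$. Each $x_i$ is a unit times a monomial in $y$, and every $y_j$ divides $u$.

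Put $\mathfrak S'=W[[y,z]]$. Lift $A\to A'$ to a local $W$-algebra map $\iota:\mathfrak S\to\mathfrak S'$ which has these same properties. Set
$$R'=R'_\eta=\mathfrak S'/(\iota E).$$
The map $\rho_0:R\to R'$ induced by $\iota$ makes $R'$ an $\mathcal O$-algebra. The ring $R'$ is regular with parameters $(y,z)$. In it, $\varpi$ is a unit times a monomial in $y$, and $d\log\varpi\neq0$ by Proposition 2.6.1. Theorem A therefore follows from the next statement.

**Reduction principle 2.7.1.** — *There is a surjection $\eta\mapsto\eta^+$ from the closed points of $Y$ onto the closed points of $S^+$ above $s$, such that $\widehat{\mathcal O}_{S^+,\eta^+}\simeq R'_\eta$ as $\mathcal O$-algebras.*

## 3. — Comparison of the local rings

The map $\iota$ need not commute with Frobenius. As a result, the $p$-divisible groups that we construct over $R'$ need not be the pull-backs of $X$ by $\rho_0$. We bound the discrepancy, and then compare degrees by means of a suitable valuation.

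### 3.1. — Tilts

Let $R^+$ be the normalization of $R$ in the level cover. The scheme $S^+\times_{S'}\mathrm{Spec}\,R$ is the normalized blow-up of an ideal $J\subset R^+$ satisfying (2.5.2).

Let $R_\infty$ be the perfectoid ring obtained from $R$ by adjoining compatible $p$-power roots of $(x,t)$ and completing $p$-adically. Its tilt is the $u$-adic completion of $A^{\rm perf}$. By (D3) and almost purity, $R^+\otimes_RR_\infty[1/p]$ is perfectoid, with tilt $A^+\otimes_AR_\infty^\flat[1/u]$.

A valued point $\xi$ of $R^+$, together with a choice of roots of the $\xi(x_i)$ and $\xi(t_j)$, thus gives a map $\xi^\flat:A^+\to\mathcal O_{C^\flat}$. We call it a *tilt* of $\xi$. It lifts uniquely to $Y$, and $v(\xi^\flat\mathcal J)=\psi(\xi)$. We use two facts from [KL, §3.6].

- Every real valuation of $A^+$ which is nonnegative and satisfies $0<v(u)<\infty$ comes from a tilt.
- (Scholze's approximation lemma.) For $j\in R^+$ and $c>0$, there is $j^\flat\in(A^+)^{\rm perf}[1/u]$ such that, for all $\xi$ and all its tilts,
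$$\min\big(v(\xi j),\,c\,v(p)\big)=\min\big(v(\xi^\flat j^\flat),\,c\,v(p)\big).\tag{3.1.1}$$

### 3.2. — A morphism $\mathrm{Spec}\,R'\to S^+$

By (D2), the element $\iota(\Psi)$ defines a polarized chain $X'$ over $R'$ which deforms $X_s$. Its de Rham chain is trivialized, and $q\circ\rho_0$ lifts its Hodge filtration to $\widetilde M$. Lemma 2.3.1 gives an $\mathcal O$-algebra map $\rho:R\to R'$ and an isomorphism $\rho^*X\simeq X'$.

The two trivializations of the de Rham chain differ by an element $\gamma\in\mathcal G(R')$, congruent to $1$ modulo the maximal ideal. As points of $\widetilde M$,
$$q\circ\rho=\gamma\cdot(q\circ\rho_0).\tag{3.2.1}$$
Since $\mathcal G$ preserves the boundary components, $\rho(x_i)/\rho_0(x_i)$ is a unit. If $\gamma\equiv1$ modulo an ideal, then $\rho\equiv\rho_0$ and $\rho(x_i)/\rho_0(x_i)\equiv1$ modulo that ideal.

The tautological element $h\in G(A'[1/u])$ defines a level structure on $X'$ over $R'_\infty[1/p]$, where $R'_\infty$ is formed with the roots of $(y,z)$.

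**Lemma 3.2.2.** — *This level structure descends to $R'[1/p]$.*

*Proof*: The group $G$ acts faithfully on the sum of the quotients $\Lambda/\Lambda'$ of consecutive lattices of $\mathcal L$, together with the similitude line. The latter is treated in the same way, using $\mu_{p^\infty}$.

Let $\lambda\in\Lambda/\Lambda'$. The vector $h\lambda$ satisfies $\sigma(h\lambda)=b\,h\lambda$, and $b$ is integral. Since $A'$ is normal, $h\lambda$ is integral. It therefore defines a surjection
$$\mathcal M_\Lambda\oplus\mathfrak S'\longrightarrow\mathcal M_\Lambda/\mathcal M_{\Lambda'},\qquad(m,a)\mapsto m-a\,h\lambda,$$
which commutes with $\Psi$ when $\Psi=1$ on $\mathfrak S'$.

The target is free over $A'$. So the kernel is free over $\mathfrak S'$, and it is preserved by $\Psi$ and by $\iota(E)\Psi^{-1}$. By (D2), it comes from a $p$-divisible group over $R'$ mapping to $X'_\Lambda\times\mathbb Q_p/\mathbb Z_p$. Over $R'_\infty[1/p]$, the Tate module of this group is the preimage of the graph of the section $h\lambda$. Hence that section is defined over $R'[1/p]$. $\square$

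We obtain a map $f:\mathrm{Spec}\,R'\to\mathrm{Spec}\,R^+$ above $\rho$.

Let $a$ be a valued point of $R'$ centred at the maximal ideal. A choice of roots of the $a(y_j)$ and $a(z_j)$ gives a map $a^\flat:A'\to\mathcal O_{C^\flat}$. By the definition of $\psi$, we have $\psi(f(a))=v(a^\flat\mathcal J)$. The ideal $\mathcal JA'$ is generated by a monomial $y^c$, so $JR'$ and $y^{Nc}$ have the same value at every such $a$. Applying this to all monomial valuations gives $JR'=(y^{Nc})$.

Thus $f$ lifts to $S^+$. Let $\eta^+$ be the image of the closed point. We have a local homomorphism
$$\mathcal R:=\widehat{\mathcal O}_{S^+,\eta^+}\longrightarrow R' .$$
By excellence, $\mathcal R$ is a normal domain of dimension $n$.

### 3.3. — The discrepancy

Put $\mathfrak b=(y)+(z')(z)+(z'')^{2p}\subset R'$. This ideal contains $p$.

**Lemma 3.3.1.** — *We have $\gamma\equiv1$ modulo $\mathfrak b$.*

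*Proof*: Consider the rings
$$\mathfrak N_1=W[z]/(z)^2,\qquad\mathfrak N_2=W[z'']/(z'')^{2p}.$$
With the ideal $(p)$, they are quotient prisms of $\mathfrak S'$. The ideal $\mathfrak b$ is the kernel of $R'\to\mathfrak N_1/p\times\mathfrak N_2/p$.

Suppose that the map $R\to\mathfrak N_i/p$ given by $\rho$ lifts to a map of prisms $\lambda:\mathfrak S\to\mathfrak N_i$. Then $\mathcal M(X')(\mathfrak N_i)$ has two trivializations. They differ by an element $g\in\mathcal G(\mathfrak N_i)$ with
$$\lambda(\Psi)\,g=\varphi(g)\,\iota(\Psi),\qquad g\equiv1\bmod(z).$$
By (D1), the image of $\gamma$ in $\mathcal G(\mathfrak N_i/p)$ is that of $\varphi(g)$.

For $i=1$, take any lift with $\lambda(x_j)=0$ for $j\le r_0$ and $\lambda(t_j)\in(z)$. It commutes with $\varphi$, because $\varphi$ kills $(z)$. For the same reason $\varphi(g)=1$.

It follows that $\rho\equiv\rho_0$ modulo $(y)+(z)^2$. So for $i=2$ we can take $\lambda(x_j)=0$ and $\lambda(t_j)\in(z'')^2$. This commutes with $\varphi$, because $\lambda(t_j)^p=0=\varphi\lambda(t_j)$. Modulo $(z'')^2$, both $\lambda(\Psi)$ and $\iota(\Psi)$ equal the constant term of $\Psi$, and $\varphi(g)\equiv1$. Hence $g\equiv1$ modulo $(z'')^2$, and so $\varphi(g)=1$. $\square$

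**Lemma 3.3.2.** — *Let $a$ be a valued point of $R'$ centred at the maximal ideal. Put $\xi=f(a)$ and $\delta=v(a\mathfrak b)>0$. For every tilt $\xi^\flat$, the points $\xi^\flat$ and $a^\flat$ of $Y$ are congruent modulo elements of valuation at least $\delta/p$. In particular $\xi^\flat$ is centred at $\eta$. Moreover,*
$$v(\xi^\flat y_j)=v(a^\flat y_j),\qquad v(\xi^\flat z'_j-a^\flat z'_j)\ge\delta .$$

*Proof*: Modulo $p^\flat$, the restrictions of $\xi^\flat$ and $a^\flat$ to $A/u=R/p$ are $a\circ\rho$ and $a\circ\rho_0$. By Lemma 3.3.1 they agree to precision $\delta$. This gives the assertion on the $z'_j$, which are among the $t_j$.

Write $\iota(x_i)=e_i\,y^{n_i}$ with $e_i$ a unit. Then $\rho(x_i)=e'_i\,y^{n_i}$ with $e'_i\equiv e_i$ modulo $\mathfrak b$. Since
$$\big(\xi^\flat x_i/a^\flat y^{n_i}\big)^\sharp=a(e_i'),$$
the ratio $\xi^\flat x_i/a^\flat x_i$ equals $1$ to precision $\delta$.

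The maps of prisms from $\mathfrak S$ and $\mathfrak S'$ to $W(\mathcal O_{C^\flat})$ give two trivializations of the same Dieudonné module. They differ by an element $g$ such that $\varphi(g)$ maps to $a(\gamma)$ in $\mathcal G(\mathcal O_C)$. So the image $\bar g\in G(\mathcal O_{C^\flat})$ equals $1$ to precision $\delta/p$, and $\xi^\flat(h)=\bar g\,a^\flat(h)$.

The two points of $Z$ therefore differ by an element of $(\mathbb G_m^r\times G)(\mathcal O_{C^\flat})$ which equals $1$ to precision $\delta/p$. This group preserves the boundary components, which gives the assertion on the $y_j$. The congruence in $Y$ follows because $Y$ is closed in $\mathrm{Spec}\,A\times Z$. $\square$

### 3.4. — The map $\mathcal R\to R'$ is an isomorphism

Denote the parameters $(y,z)$ by $\theta_1,\dots,\theta_n$. Give them real weights $w_1,\dots,w_n$, linearly independent over $\mathbb Q$, such that
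$$w(z''_j)\in[1,\,1+1/p),\qquad w(z'_j)\in[p,\,p+1),\qquad w(y_j)\ge p+1 .$$
Let $\nu$ be the associated monomial valuation of $R'$, with value group $\Gamma=\bigoplus\mathbb Zw_i$. Let $a$ be a valued point inducing $\nu$, and put $\xi=f(a)$.

Here $\delta\ge p+1$. So $\delta>w(z'_j)$ and $\delta/p>w(z''_j)$, and Lemma 3.3.2 gives
$$v(\xi^\flat\theta_i)=w_i\quad\text{for all $i$ and every tilt }\xi^\flat .\tag{3.4.1}$$
Let $\Sigma\subset\Gamma$ be the semigroup of finite values of $\nu$ on $\mathcal R$.

*Step 1: $\Sigma$ generates $\Gamma$.* Let $L_0\subset C$ be the fraction field of $\xi(R^+)$. Fix a tilt, and let $L_m$ be the field generated over $L_0$ by the chosen $p^m$-th roots of the $n$ parameters $(x,t)$. Let $\Gamma_m$ be the value group of $L_m$. Then $\Gamma_0\subset\Gamma$ and $[\Gamma_m:\Gamma_0]\le p^{mn}$.

It suffices to prove that $p^{-m}\Gamma\subset\Gamma_m$ for some $m$. Indeed, this gives $p^{mn}[\Gamma:\Gamma_0]\le p^{mn}$, and so $\Gamma_0=\Gamma$. By (3.4.1), $\Gamma$ lies in the group generated by finitely many finite values $v(\xi^\flat j)$ with $j\in A^+$. So we must show that $v(\xi^\flat j)/p^m\in\Gamma_m$ for each such $j$ and all large $m$.

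Since $A^+[1/u]$ is étale over $A[1/u]$, there is an integer $c$ with $u^c(A^+)^{1/p}\subset A^+A^{1/p}$. Iterating gives $u^{2c}(A^+)^{1/p^m}\subset A^+A^{1/p^m}$ for all $m$. Fix $m_0$ such that $\beta=2c/p^{m_0}<1/2$. Taking roots, we get
$$u^\beta(A^+)^{1/p^m}\subset(A^+)^{1/p^{m_0}}A^{1/p^m}\qquad(m\ge m_0).\tag{3.4.2}$$

We claim that, for large $m$, the image of the right side in $\mathcal O_{C^\flat}/p^\flat=\mathcal O_C/p$ lies in $\mathcal O_{L_m}/p$. This holds for $A^{1/p^m}$, which is generated over $A$ by the roots of the parameters. The ring $(A^+)^{1/p^{m_0}}$ is generated over $A^{1/p^{m_0}}$ by finitely many elements. By 3.1, their images under $\sharp$ lie in the closure of $\bigcup L_m$. This proves the claim.

Apply (3.4.2) to $u^\beta$ and to $u^\beta j^{1/p^m}$. For large $m$ both have value less than $v(p)$. So both values lie in $\Gamma_m$, and so does their difference.

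*Step 2: $\Sigma$ contains a positive multiple of each $w_i$.* Since $\mathcal J\mathcal O_Y$ is ample, we can write $\theta_i=j/j_0$. Here $j,j_0\in A^+$ are sections of some $\mathcal J^c\mathcal O_Y$, and $j_0$ generates this sheaf at $\eta$. The value of $j$ is at least $c\psi$ at every tilt of every valued point. By (3.4.1), it equals $c\psi(\xi)+w_i$ at every tilt of our point $\xi$.

Apply Lemma 2.5.1 to the factor of $R^+$ through which $\xi$ passes. After a choice of roots of $(x,t)$, the ring $A^+$ maps to $T^\flat$. Take for $I$ the ideal generated by $j$ and a high power of $p^\flat$. We obtain an ideal $J_1$ and an integer $N_1$ such that $v(J_1)\ge N_1c\psi$ everywhere, and
$$v(\xi J_1)=N_1\big(c\psi(\xi)+w_i\big).$$
Replacing $J_1$ by a power, we may assume that $N$ divides $N_1$. On the normalized blow-up of $J$, the fractional ideal $J_1J^{-N_1c/N}$ is then integral. Its value at $\xi$ is $N_1w_i$.

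*Step 3: the degree.* Choose $f_i\in\mathcal R$ with $\nu(f_i)=N_iw_i$ and $N_i>0$. Put $\mathfrak q=(f_1,\dots,f_n)$ and $\kappa=\min N_iw_i$. Replacing the $f_i$ by suitable powers, we may assume that
$$\prod_i\frac{N_iw_i}{\kappa}<2 .$$

The initial form of $f_i$ is a nonzero scalar times $\theta_i^{N_i}$. So $R'/\mathfrak qR'$ has length at most $\prod N_i$. Hence $R'$ is finite over $\mathcal R$. The map $\mathcal R\to R'$ is injective, since both rings are domains of dimension $n$. For Hilbert–Samuel multiplicities, we have
$$[R':\mathcal R]\;e(\mathfrak q)=e(\mathfrak qR')\le\prod N_i .$$

By Steps 1 and 2, $\Sigma$ contains $\bigoplus\mathbb N\,N_iw_i$ and meets every coset of $\bigoplus\mathbb ZN_iw_i$ in $\Gamma$. It therefore contains a translate of $\bigoplus\mathbb Nw_i$. Elements of $\mathfrak q^l$ have value at least $l\kappa$, so
$$\mathrm{length}(\mathcal R/\mathfrak q^l)\ \ge\ \#\{\zeta\in\Sigma:\zeta<l\kappa\}\ \sim\ \frac{(l\kappa)^n}{n!\prod w_i}.$$
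Thus $e(\mathfrak q)\ge\kappa^n/\prod w_i$, and so $[R':\mathcal R]<2$. The extension is finite and birational, and $\mathcal R$ is normal. Hence $\mathcal R=R'$.

### 3.5. — Every closed point is obtained

Let $\zeta$ be a closed point of $S^+$ above $s$. Choose a valued point $\xi$ centred at $\zeta$ and defined over a finite extension of $L$. A tilt $\xi^\flat$ is centred at some closed point $\eta\in Y$. Put $\xi_1=f(a)$, where $a$ is a valued point of $R'_\eta$ centred at the maximal ideal. Then $\xi_1$ is centred at $\eta^+$, and its tilts are centred at $\eta$ by Lemma 3.3.2.

Suppose that $\zeta\ne\eta^+$. Some section $j\in R^+$ of a power $J^c$ on the blow-up generates it at $\zeta$ but not at $\eta^+$. Thus $v(j)\ge cN\psi$ everywhere, with equality at $\xi$ and strict inequality at $\xi_1$.

By (3.1.1), there is $j^\flat\in(A^+)^{\rm perf}[1/u]$ with the same properties at the tilts. For large $m$, the element $(j^\flat)^{p^m}$ lies in $A^+[1/u]$. Testing on the boundary divisors of $Y$ shows that it is a section of $\mathcal J^{cNp^m}\mathcal O_Y$. The equality at $\xi^\flat$ says that it generates this sheaf at $\eta$. The strict inequality at $\xi_1^\flat$ says that it does not. This contradiction completes the proof of 2.7.1. $\square$

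## 4. — Products of matrices and the proof of Theorem B

### 4.1. — Polygons

For a single group $\mathrm{GL}_n$, the space $\mathcal C$ is a line bundle over the wonderful compactification of $\mathrm{PGL}_n$. Let $\overline{\mathcal C}$ be its completion to a $\mathbb P^1$-bundle. The chart (2.2.1) shows that $\mathrm{Lie}(\mathrm{GL}_n\times\mathrm{GL}_n)$ generates the log tangent bundle of $\overline{\mathcal C}$. By [K, 3.12] we obtain:

**(∗)** *A morphism of log schemes from a log smooth scheme to a product of copies of $\overline{\mathcal C}$, equivariant for all two-sided translations, is log smooth.*

This holds over $\mathbb Z$, over $k$ and over $\mathcal O$.

We use the following theorem of Lafforgue ([L 1], [L 2]).

*The quotient $\mathrm{PGL}_n^3/\mathrm{PGL}_n$ has a projective $\mathrm{PGL}_n^3$-equivariant compactification over $\mathbb Z$. It is smooth over the toric stack of a normal toric scheme, and the preimage of the open point is $\mathrm{PGL}_n^3/\mathrm{PGL}_n$. The three projections to $\mathrm{PGL}_n^2/\mathrm{PGL}_n$ extend to morphisms to the wonderful compactification.*

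With four or more factors, the smoothness asserted in [L 1] fails in general [L 2]. We use only the case of three factors.

**Proposition 4.1.1.** — *For each $N\ge1$ there is a projective log smooth scheme $\Omega_N$ over $\mathbb Z$, with interior $\mathrm{GL}_n^N$, such that:*

- *the action $(a_i)\mapsto(g_{i-1}a_ig_i^{-1})$ of $\mathrm{GL}_n^{N+1}$ extends to $\Omega_N$;*
- *each $a_i$, and the product $a_1\cdots a_N$, extends to a log smooth morphism $\Omega_N\to\overline{\mathcal C}$.*

*Proof*: Take $\Omega_1=\overline{\mathcal C}$. Over Lafforgue's space, form the product of the two $\mathbb P^1$-bundles corresponding to $a_1$ and $a_2$. The product $a_1a_2$ is a rational section of the third line bundle, and it is invertible on the interior. After a subdivision it extends to a section of the third $\mathbb P^1$-bundle. This gives $\Omega_2$, and the three morphisms are log smooth by (∗).

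For $N>2$, let $\Omega_N$ be the log fibre product $\Omega_{N-1}\times_{\overline{\mathcal C}}\Omega_2$. It is formed with the product map of $\Omega_{N-1}$ and the first projection of $\Omega_2$. Both are log smooth, so $\Omega_N$ is log smooth. The last assertion follows from (∗). $\square$

The morphism $\Omega_N\to\overline{\mathcal C}^N$ is an isomorphism over $\mathrm{GL}_n^N$, since it has a section there with dense image. For a product of general linear groups, we take the product of these spaces.

### 4.2. — The Lang map

This argument adapts Lafforgue's compactification of the Lang isogeny [L 1].

On $G_k$, the morphism $\sigma$ is the entrywise $p$-th power followed by an automorphism. Locally on $\overline{\mathcal C}$, the universal element has the form $g_1\mathbf dg_2$. Here $g_1,g_2$ are regular points of $G$, and $\mathbf d$ is diagonal with entries invertible on the interior. Its image under $\sigma$ has the same form. After a subdivision, the diagonal entries of that image are comparable under divisibility, with each other and with $1$. So $\sigma$ extends to a morphism from a subdivision of $\overline{\mathcal C}$ to $\overline{\mathcal C}$.

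Write $(b,h)$ for the coordinates on $\Omega_2$. On a subdivision $\Omega'$ of $\Omega_{2,k}$, both $\sigma(h)$ and $bh$ are then morphisms to $\overline{\mathcal C}$. Let $\overline G$ be their equalizer in fine and saturated log schemes. It is projective, and its interior is $G$.

We check that $\overline G$ is log smooth. Let $T_0\subset T$ be a strict square-zero thickening, and let $T_0\to\overline G$ be given. Locally, lift it to a map $T\to\Omega'$. The log differential of $\sigma(h)$ is zero, since it is zero on the interior. Hence the resulting map $\sigma(h):T\to\overline{\mathcal C}$ does not depend on the lift. Since $bh$ is log smooth, we can change the lift so that $bh$ equals this map. The new lift factors through $\overline G$.

Let $\widetilde G$ be the preimage of $\mathcal C$ under $b$. The actions $(b,h)\mapsto(\sigma(g)bg^{-1},\,gh\gamma)$, for $g\in G_k$ and $\gamma\in G(\mathbb F_p)$, extend to it. This proves Theorem B b). $\square$

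### 4.3. — The local model

We combine the splitting models of Pappas and Rapoport [PR 1] with Faltings's reduction to matrix equations [F]. The use of Lafforgue's spaces to resolve these equations is due to Genestier [G]. His argument relies on the smoothness statement of [L 1] for any number of factors, so we use Proposition 4.1.1 in its place.

It suffices to treat one index $\tau$, and then to take the log product over $\mathcal O$. Let $\pi_1,\dots,\pi_e\in\mathcal O$ be the roots of $P$. Let $r_j$ be the multiplicity of $\pi_j$ as an eigenvalue of $\pi$ on the generic fibre of $\mathfrak t_i$.

*One eigenvalue.* Let $M_j$ classify the quotient diagrams $\mathbf\Lambda\otimes\mathcal O_T\to\omega$ such that each $\omega_i$ is locally free of rank $r_j$ and $\pi$ acts by $\pi_j$. Let $\mu_j$ be the scheme of $N$-tuples of $r_j\times r_j$ matrices whose cyclic products all equal $\pi_j$. By (2.1.1), the scheme of points of $M_j$ with bases of the $\omega_i$ is open in a vector bundle over $\mu_j$.

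Take the log fibre of the product map $\Omega_N\to\overline{\mathcal C}$ over the $\mathcal O$-point $\pi_j\cdot\mathrm{Id}$. Let $\widetilde\mu_j$ be its open subset where every $a_i$ lies in $\mathcal C$. It is log smooth over $\mathcal O$, and it is proper and $\mathrm{GL}_{r_j}^N$-equivariant over $\mu_j$. On the generic fibre all the matrices are invertible, so $\widetilde\mu_j\to\mu_j$ is an isomorphism there.

Pulling back and forgetting the bases, we obtain a log smooth modification $\widetilde M_j\to M_j$. It is equivariant under the automorphisms of $\mathbf\Lambda/(\pi-\pi_j)$. On it, the cokernels of the maps $\omega_{i-1}\to\omega_i$ have invertible Fitting ideals.

Let $\Lambda$ be the kernel of $\mathbf\Lambda\to\omega$. Its terms are locally free over $\mathcal O_T[\pi]$, and its transition maps remain injective after any base change. So their cokernels $Q_i(\Lambda)$ are locally free over $\mathcal O_T$. A dimension count shows that $Q_i(\Lambda)$ has the same rank as $Q_i$. Moreover
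$$\mathrm{coker}\big(Q_i(\Lambda)\to Q_i\otimes\mathcal O_T\big)=\mathrm{coker}(\omega_{i-1}\to\omega_i).\tag{4.3.1}$$

*All eigenvalues.* Let $M^{\rm spl}$ classify the sequences of diagrams
$$\mathbf\Lambda=\Lambda^0\supset\Lambda^1\supset\dots\supset\Lambda^e$$
such that each $\Lambda_i^{j-1}/\Lambda_i^j$ is locally free of rank $r_j$ and killed by $\pi-\pi_j$. This scheme is projective. The quotient $\mathfrak t=\Lambda^0/\Lambda^e$ identifies its generic fibre with that of $M$.

Put $P_j=\pi\prod_{l>j}(\pi-\pi_l)$. The diagram $\Lambda^j/P_j$ is locally isomorphic to $\mathbf\Lambda/P_j$. Near the special fibre, this follows by lifting bases of the $Q_i(\Lambda^j)$ and applying (2.1.1) and Nakayama's lemma. On the generic fibre, it follows from the Chinese remainder theorem.

Let $M^\square\to M^{\rm spl}$ be the torsor of such trivializations, for $1\le j\le e$. Its group $\prod_j\mathrm{Aut}(\mathbf\Lambda/P_j)$ is smooth with connected fibres. Since $P_j\Lambda^j\supset P_{j-1}\Lambda^{j-1}$, we have
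$$M^\square=\prod_jM_j^\square,$$
where $M_j^\square\to M_j$ is the torsor of trivializations of $\Lambda/P_j$.

Let $\widetilde M_j^\square$ be the pull-back of this torsor to $\widetilde M_j$. By (4.3.1), the maps $Q_i(\Lambda)\to Q_i$ define a morphism $\widetilde M_j^\square\to\mathcal C$, where $\mathcal C$ is now formed for $\prod_i\mathrm{GL}(Q_i)$. This group acts both on $\mathbf\Lambda$ and on the trivialization, so the morphism is equivariant for two-sided translations. By (∗), the log product $\prod_j\widetilde M_j^\square$ is log smooth over $\overline{\mathcal C}{}^{\,e}_{\mathcal O}$. Hence
$$\Big(\prod_j\widetilde M_j^\square\Big)\times_{\overline{\mathcal C}^{\,e}}\Omega_e$$
is log smooth over $\mathcal O$.

This scheme is proper over $M^\square$ and has the same generic fibre. It is equivariant under the group of the torsor, so it descends to a modification of $M^{\rm spl}$. Being flat, this modification maps to $M$. On it, the composite $Q_i(\Lambda^e)\to Q_i$ defines a point of $\mathcal C$. The cokernel of this composite is $N_{(\tau,i)}$, whose Fitting ideals are therefore invertible.

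The group $\mathrm{Aut}(\mathbf\Lambda/P_0)$ acts on the whole construction. It surjects smoothly onto $\mathrm{Aut}(\mathbf\Lambda/P)$. The kernel is flat and acts trivially on the generic fibre, so it acts trivially. Thus $\mathcal G$ acts. A final subdivision makes the scheme regular with strict normal crossings. This proves Theorem B a), and with it Theorem A. $\square$

## 5. — Complements and remarks

### 5.1. — Semistable reduction and tameness

**Corollary 5.1.1.** — *a) After a finite extension of $L$, the variety $\mathrm{Sh}_{K^+}$ has a semistable model which is proper over the base change of $S$.*

*b) For $\ell\ne p$, the wild inertia group of $L$ acts trivially on the nearby cycle sheaves $R^i\Psi(\mathbb Z/\ell^m)$ of $S^+$. If $S$ is proper, it acts trivially on the $\ell$-adic cohomology of $\mathrm{Sh}_{K^+}$.*

*Proof*: A log smooth $\mathcal O$-scheme whose log structure is trivial on the generic fibre becomes semistable after a finite base change and a subdivision [S]. This gives a). The nearby cycles of a log smooth scheme are tame [N]. This gives b), by proper base change. $\square$

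### 5.2. — Remarks

1) The model $S^+$ depends on the choice of subdivisions, and in general it is not finite over $S$. It is constructed over $\mathcal O$. We do not claim that it descends to the reflex field.

2) Like the models of [T], it is defined by placing the tilted level structure $h$ in an equivariant partial compactification of $G$. Regularity comes from choosing a compactification on which the Lang map also extends, and from the comparison in section 3.

3) The hypotheses on the group serve to make $G_k$ a product of general linear groups and to remove the polarization from the local model. The present argument does not cover symplectic groups of higher rank, orthogonal groups, or unitary groups for which $F/F_0$ ramifies above $p$.
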